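\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\vphi}{\varphi}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Analytic capacity and $\gamma_+$]{A short proof of the comparability
of analytic capacity and the capacity $\gamma_+$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A theorem of Tolsa says that the analytic capacity $\gamma$ is comparable to
the capacity $\gamma_+$, in whose definition only Cauchy transforms of positive
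measures are allowed. We give a short self-contained proof, which yields
$\gamma\leq 10^8\gamma_+$. It uses no $T(b)$ theorem and no boundedness theorem
for singular integrals. Their role is taken by the exponential of a Cauchy
transform whose real part is bounded below.
\end{abstract}

\maketitle

\section{Introduction}

Let $E\subset\C$ be compact. Its {\em analytic capacity} is the number
$$\gamma(E)=\sup|f'(\infty)|,\qquad f'(\infty)=\lim_{z\to\infty}zf(z),$$
where $f$ runs over the analytic functions on $\C\setminus E$ with $|f|\leq1$
and $f(\infty)=0$. (Composition with an automorphism of the unit disk shows that
the normalization at $\infty$ does not affect the supremum.) For an arbitrary
set, one takes the supremum of $\gamma$ over its compact subsets. Ahlfors
\cite{Ahlfors} identified the compact sets of zero capacity with the removable
sets for bounded analytic functions, and Vitushkin \cite{Vitushkin} based his
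theory of rational approximation on $\gamma$.

The {\em Cauchy transform} of a finite complex measure $\nu$ is the function
$$\CC\nu(z)=\int\frac{d\nu(\xi)}{\xi-z},$$
defined almost everywhere with respect to planar Lebesgue measure $\LL^2$.
Allowing only Cauchy transforms of positive measures as competitors leads to the
{\em capacity $\gamma_+$} (see \cite{Murai}):
$$\gamma_+(E)=\sup\bigl\{\mu(E):\ \mu\geq0,\ \operatorname{supp}\mu\subset E,\
\|\CC\mu\|_{L^\infty(\C)}\leq1\bigr\}.$$
Clearly $\gamma_+\leq\gamma$. Our purpose is to give a simple proof of the
converse estimate, which is the main theorem of \cite{Tolsa03}.

\begin{theorem}[Tolsa]\label{main}
Every compact set $E\subset\C$ satisfies
$$\gamma(E)\leq A\,\gamma_+(E),$$
where $A$ is an absolute constant. One can take $A=10^8$.
\end{theorem}

Together with the description of $\gamma_+$ in \cite{Tolsa99}, this result
solves Painlev\'e's problem: the non removable compact sets are those which
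carry a nonzero positive measure of linear growth and finite curvature. It also
gives the countable semiadditivity of $\gamma$, likewise due to Tolsa
\cite{Tolsa03}, which we deduce in Remark \ref{remsemi}.

\begin{theorem}[Tolsa]\label{semi}
If a compact set $E$ is the union of Borel sets $E_1,E_2,\ldots$, then
$\gamma(E)\leq16A\sum_i\gamma(E_i)$.
\end{theorem}

The proof in \cite{Tolsa03} has three main components: the theory of $\gamma_+$
developed in \cite{Tolsa99,Tolsa02} by means of non doubling
Calder\'on-Zygmund theory; an induction on scales, which originates in the work
of Mateu, Tolsa and Verdera \cite{MTV}; and the $T(b)$ theorem of Nazarov, Treil
and Volberg \cite{NTV}, which followed David's solution of Vitushkin's
conjecture \cite{David}. The last one requires suppressed kernels, adapted
martingales and random dyadic lattices. All the later accounts known to us,
such as \cite{Volberg,Dudziak,TolsaBook}, also depend on a $T(b)$ theorem of
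this kind; see \cite{FV} for a recent treatment of it. Very recently, Sarkar
\cite{Sarkar} has used theta functions to show that
$\gamma(E\cup F)\leq\gamma(E)+\gamma(F)$ for compact sets. His main results do
not concern $\gamma_+$, and we do not use them.

The proof below needs neither the $T(b)$ theorem nor the previous theory of
$\gamma_+$. Apart from textbook facts (the theorems of Hahn-Banach and Schauder,
the maximum principle, and Vitali's covering lemma), we only quote Melnikov's
elementary identity \eqref{mel} for three points of the plane.

Several ideas are borrowed. From \cite{MTV,Tolsa03} we keep the idea of covering
$E$ at an intermediate scale and arguing by induction. In particular, our Lemma
\ref{main2} is a variant of assertions (a) and (b) in the First Main Lemma of
\cite{Tolsa03}, with a different proof. Lemma \ref{curv} is a form of the known
lower bound for capacity in terms of curvature \cite{Melnikov,Tolsa99}, and we
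use curvature there as in \cite{MV,Verdera}. Estimating $\gamma$ from above by
test functions goes back to Garabedian \cite{Garabedian}, and Hahn-Banach
arguments for $\gamma_+$ appear in \cite{DO,Tolsa02}. The device of producing a
function with large real part by duality, and then exponentiating it, is that of
Forelli's lemma on uniform algebras (see \cite{Forelli} and
\cite[Chapter II]{Gamelin}). As far as we know, the new points are the use of
this device in place of the $T(b)$ theorem, the resulting multiplicative form of
the induction, and the fixed point proof of Lemma \ref{curv}.

Section \ref{secnot} fixes the notation, and Section \ref{secout} explains the
strategy. Section \ref{secpre} contains the estimates involving curvature. The
two Main Lemmas are proved in Sections \ref{secm1} and \ref{secm2}, and the
induction is carried out in Section \ref{secfin}.

\section{Notation and background}\label{secnot}

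We write $B(x,r)$ for the closed disk with center $x$ and radius $r$, and
$\lambda B$ for the disk concentric with $B$ whose radius is $\lambda$ times
larger. The set $U_\rho(E)=\{z:\dist(z,E)\leq\rho\}$ is the closed
$\rho$-neighborhood of $E$. We fix a smooth radial function $\psi\geq0$ with
integral $1$, supported on $B(0,1)$, and set
$\psi_\rho(z)=\rho^{-2}\psi(z/\rho)$. We will also use the cutoff
$$\theta(s)=\min\bigl(1,\max(0,2-s)\bigr),$$
which is $1$-Lipschitz, equals $1$ for $s\leq1$, and vanishes for $s\geq2$.

\subsection{Cauchy transforms}
All measures are finite Borel measures on $\C$, and $\|\nu\|$ is the total
variation of $\nu$. Let $\MM$ be the class of complex measures with bounded
density with respect to $\LL^2$, and $\DD\subset\MM$ the class of those whose
density is smooth and compactly supported.

Since $\int_{B(x,r)}|\xi-z|^{-1}d\LL^2(z)\leq2\pi r$ for all $\xi$, every measure
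$\nu$ satisfies
\begin{equation}\label{loc}
\int_{B(x,r)}|\CC\nu|\,d\LL^2\leq2\pi r\,\|\nu\|.
\end{equation}
Recall also that $\dbar\,\CC\nu=-\pi\nu$ as distributions. If $\nu\in\MM$, then
$\int|\xi-z|^{-1}d|\nu|(\xi)$ is bounded in $z$, and $\CC\nu$ is continuous and
vanishes at $\infty$. By Fubini's theorem,
\begin{equation}\label{fub}
\int\CC\nu\,d\mu=-\int\CC\mu\,d\nu\qquad\text{for $\nu\in\MM$ and any measure $\mu$.}
\end{equation}
In particular,
\begin{equation}\label{dual}
\|\CC\mu\|_\infty=\sup\Bigl\{\Bigl|\int\CC\nu\,d\mu\Bigr|:\ \nu\in\DD,\ \|\nu\|\leq1\Bigr\}.
\end{equation}

\subsection{Elementary properties of $\gamma_+$}
The capacity $\gamma_+$ is monotone, and $\gamma_+(B(x,r))\leq r$ by Schwarz's
lemma. Let $K$ be compact, $\nu\in\MM$ and $t>0$. Applying \eqref{fub} to the
measures $\mu$ in the definition of $\gamma_+(K)$, we see that
\begin{equation}\label{weak}
\re\CC\nu\geq t\ \text{ on $K$}\quad\Longrightarrow\quad\gamma_+(K)\leq\|\nu\|/t.
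\end{equation}
Moreover,
\begin{equation}\label{outer}
\lim_{\rho\to0}\gamma_+(U_\rho(K))=\gamma_+(K).
\end{equation}
Indeed, almost extremal measures for $U_\rho(K)$ have a weak$^*$ limit point
$\mu$ as $\rho\to0$. It is supported on $K$, its mass is the limit in
\eqref{outer}, and $\|\CC\mu\|_\infty\leq1$ by \eqref{dual}.

\subsection{Curvature}
For distinct points $z_1,z_2,z_3$, let $c(z_1,z_2,z_3)$ be the reciprocal of the
radius of the circle through them, or $0$ if they are collinear. Melnikov's
identity \cite{Melnikov} reads
\begin{equation}\label{mel}
c(z_1,z_2,z_3)^2=\sum_{s}\frac1{(z_{s_2}-z_{s_1})\,\overline{(z_{s_3}-z_{s_1})}},
\end{equation}
the sum being over the six permutations of $\{1,2,3\}$. All we need from it is
that the sum is nonnegative. For positive measures in $\MM$, put
$$c^2(\mu_1,\mu_2,\mu_3)=\iiint c(z_1,z_2,z_3)^2\,d\mu_1(z_1)\,d\mu_2(z_2)\,d\mu_3(z_3),$$
and $c^2(\mu)=c^2(\mu,\mu,\mu)$. Each term of \eqref{mel} is absolutely
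integrable with respect to such measures. So no truncations are needed, and for
positive $\mu,\sigma\in\MM$ we have exactly
\begin{align}
c^2(\mu)&=6\int|\CC\mu|^2\,d\mu,\label{mv1}\\
c^2(\mu,\sigma,\sigma)&=2\int|\CC\sigma|^2\,d\mu
+4\re\int\CC\sigma\,\overline{\CC\mu}\,d\sigma.\label{mv2}
\end{align}

\subsection{Test functions}
Let $\A$ be the algebra of bounded Lipschitz functions $v:\C\to\C$ which are
analytic outside some compact set. It contains $\CC\nu$ and $e^{\CC\nu}$ for
$\nu\in\DD$. For $v\in\A$ we denote
$$[v]=\frac1\pi\int|\dbar v|\,d\LL^2.$$
By Weyl's lemma and Liouville's theorem,
\begin{equation}\label{rep}
v=v(\infty)+\CC\nu,\qquad\text{where }\ \nu=-\frac1\pi\,\dbar v\,\LL^2\in\MM
\ \text{ and }\ \|\nu\|=[v].
\end{equation}
If $v(\infty)=1$ and $\beta$ is a complex measure, then \eqref{rep} and
\eqref{fub} give $\beta(\C)=\int v\,d\beta+\int\CC\beta\,d\nu$. Thus,
\begin{equation}\label{pair}
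|\beta(\C)|\leq\int|v|\,d|\beta|+\|\CC\beta\|_\infty\,[v].
\end{equation}

\section{Outline of the proof of Theorem \ref{main}}\label{secout}

After a regularization, we have to bound $|\beta(\C)|$ by $A\gamma_+(E)$, where
$\beta$ is a complex measure on $E$ with $|\CC\beta|\leq1$. The difficulty is
that nothing is known about the size of $\|\beta\|$. In view of \eqref{pair},
it suffices to find functions $v\in\A$ with $v(\infty)=1$ and
$[v]\leq A\gamma_+(E)$ which are {\em arbitrarily} small on $E$.

The First Main Lemma provides a Cauchy transform $h$ whose real part is larger
than $N$ on $E$ and larger than $-1$ {\em everywhere}. Because of the second
condition, $w=e^{-h}$ is bounded by $e$, and so $[w]\leq e\,[h]$. With this test
function, \eqref{pair} becomes
$$|\beta(\C)|\leq e^{-N}\|\beta\|+CN^{3/2}\gamma_+(E),$$
with $C$ absolute. This estimate takes the place of the $T(b)$ theorem. It is
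not yet sufficient, since we cannot let $N\to\infty$.

So we keep $N$ fixed and iterate. The Second Main Lemma covers $E$ by disks
$B_i$ such that both the capacity of $F=\bigcup_i2B_i$ and the sum
$\sum_i\gamma_+(E\cap2B_i)$ are controlled by $\gamma_+(E)$. Gluing test
functions for the pieces $E\cap2B_i$ gives a test function $u$ for $E$ whose
bound for $[u]$ is worse by a constant factor. However, $\dbar u$ is supported on
$F$. Hence we can multiply $u$ by an exponential $w$ which is smaller than
$e^{-N}$ on $F$. This cancels the constant factor and, at the same time, makes
the function smaller on $E$.

\section{Two preliminary lemmas}\label{secpre}

\begin{lemma}\label{curv}
Let $\mu\in\MM$ be a positive measure supported on a compact set $K$. Then, for
every $t>0$,
$$\|\mu\|\leq2t\,\gamma_+(K)+\frac3{2t^2}\,c^2(\mu).$$
\end{lemma}

\begin{proof}
We look for a measure $\sigma$ which solves
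\begin{equation}\label{fix}
\sigma=\theta\bigl(|\CC\sigma|/t\bigr)\,\mu.
\end{equation}
Define $T:C(K)\to C(K)$ by $Tf=\CC\bigl(\theta(|f|/t)\,\mu\bigr)|_K$. With
$R=\sup_z\int|\xi-z|^{-1}d\mu(\xi)$, we have $\|Tf\|_\infty\leq R$ and
$\|Tf_1-Tf_2\|_\infty\leq Rt^{-1}\|f_1-f_2\|_\infty$. Also,
$$|Tf(z)-Tf(z')|\leq\int\Bigl|\frac1{\xi-z}-\frac1{\xi-z'}\Bigr|\,d\mu(\xi),$$
and the right hand side tends to $0$ uniformly as $|z-z'|\to0$, because $\mu$ has
bounded density and compact support. So $T$ is continuous and has relatively
compact range. By Schauder's theorem it has a fixed point $f$, and
$\sigma=\theta(|f|/t)\,\mu$ solves \eqref{fix}.

The set $G=\{|\CC\sigma|>2t\}$ is open and bounded, and $\sigma(G)=0$ by
\eqref{fix}. Thus $\CC\sigma$ is analytic in $G$ and has modulus $2t$ on
$\partial G$. The maximum principle forces $G=\varnothing$. Therefore,
\begin{equation}\label{mass}
\|\sigma\|\leq2t\,\gamma_+(K).
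\end{equation}

Now set $X=\|\CC\sigma\|_{L^2(\mu)}$ and $Y=\|\CC\mu\|_{L^2(\mu)}$. Since
$0\leq\sigma\leq\mu$, from \eqref{mv2}, Cauchy-Schwarz and \eqref{mv1} we get
$$2X^2-4XY\leq c^2(\mu,\sigma,\sigma)\leq c^2(\mu)=6Y^2.$$
That is, $(X-3Y)(X+Y)\leq0$, and so $X\leq3Y$. By \eqref{fix}, the measures
$\sigma$ and $\mu$ coincide on $\{|\CC\sigma|\leq t\}$. Hence
$$\|\mu\|-\|\sigma\|\leq\mu\{|\CC\sigma|>t\}\leq\frac{X^2}{t^2}
\leq\frac{9Y^2}{t^2}=\frac{3}{2t^2}\,c^2(\mu).$$
Adding \eqref{mass}, the lemma follows.
\end{proof}

In the next lemma the support of $\mu$ is arbitrary.

\begin{lemma}\label{restr}
Let $\mu$ be a positive measure with $\|\CC\mu\|_\infty\leq1$, and let $K$ be the
union of finitely many compact sets $K_j$. Then, for every $t>0$,
$$\mu(K)\leq2t\sum_j\gamma_+(K_j)+\frac9{t^2}\,\|\mu\|.$$
\end{lemma}

\begin{proof}
Suppose first that $\mu\in\MM$, and let $\mu_j$ be the restriction of $\mu$ to
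$K_j\setminus\bigcup_{i<j}K_i$. These sets are disjoint, and so by \eqref{mv1},
$$\sum_jc^2(\mu_j)\leq c^2(\mu)\leq6\|\mu\|.$$
It remains to apply Lemma \ref{curv} to each $\mu_j$ and to sum over $j$.

In general, $\mu_\rho=\psi_\rho*\mu$ belongs to $\MM$, has the same mass as
$\mu$, and satisfies $|\CC\mu_\rho|=|\psi_\rho*\CC\mu|\leq1$ and
$\mu(K)\leq\mu_\rho(U_\rho(K))$. We apply the previous case to $\mu_\rho$ and the
sets $U_\rho(K_j)$, and we let $\rho\to0$ using \eqref{outer}.
\end{proof}

\begin{rem}\label{remsemi}
Theorem \ref{semi} is a consequence of Theorem \ref{main} and this lemma. Let
$\mu$ be any measure admissible for $\gamma_+(E)$. By inner regularity, there are
finitely many compact sets $K_j\subset E_j$ such that $\mu(\bigcup_jK_j)$ is as
close to $\|\mu\|$ as we wish. Lemma \ref{restr} with $t=6$ then gives
$\frac34\|\mu\|\leq12\sum_j\gamma(E_j)$. Thus
$\gamma(E)\leq A\gamma_+(E)\leq16A\sum_j\gamma(E_j)$.
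\end{rem}

\section{The First Main Lemma}\label{secm1}

The following result is the dual form of Lemma \ref{restr}.

\begin{lemma}[\bf First Main Lemma]\label{main1}
Let $K$ be the union of finitely many compact sets $K_j$. Let $N\geq1$ and
$\Lambda>\sum_j\gamma_+(K_j)$. Then there is a measure $\nu\in\DD$ such that
\begin{itemize}
\item[(a)] $\re\CC\nu>N$ on $K$,
\item[(b)] $\re\CC\nu>-1$ on $\C$,
\item[(c)] $\|\nu\|\leq6(N+1)^{3/2}\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $L=6(N+1)^{3/2}\Lambda$. In the Banach space $C_0$ of real continuous
functions on $\C$ vanishing at $\infty$, consider the nonempty convex sets
\begin{align*}
V&=\{\re\CC\nu:\ \nu\in\DD,\ \|\nu\|\leq L\},\\
W&=\{\vphi\in C_0:\ \vphi>N\text{ on }K,\ \vphi>-1\text{ on }\C\}.
\end{align*}
Suppose that they are disjoint. Since $W$ is open, the Hahn-Banach theorem gives
a real measure $\mu\neq0$ such that
\begin{equation}\label{sep}
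\sup_{\vphi\in V}\int\vphi\,d\mu\leq\inf_{\vphi\in W}\int\vphi\,d\mu.
\end{equation}
The set $W$ is stable under addition of nonnegative functions from $C_0$, and so
$\mu$ is positive. By \eqref{dual}, the left hand side of \eqref{sep} equals
$L\|\CC\mu\|_\infty$. The function $(N+1)\chi_K-1$ is the pointwise limit of a
uniformly bounded sequence in $W$. Consequently,
$$L\,\|\CC\mu\|_\infty\leq(N+1)\,\mu(K)-\|\mu\|.$$
In particular $\CC\mu$ is bounded. It is not zero because $\mu\neq0$, and so we
may normalize $\mu$ so that $\|\CC\mu\|_\infty=1$. Now Lemma \ref{restr}, with
$t=3(N+1)^{1/2}$, yields
$$L\leq(N+1)\,\mu(K)-\|\mu\|\leq6(N+1)^{3/2}\sum_j\gamma_+(K_j)<L.$$
This contradiction shows that $V\cap W\neq\varnothing$, as required.
\end{proof}

\section{The Second Main Lemma}\label{secm2}

From now on, $C_1=16000$.

\begin{lemma}[\bf Second Main Lemma]\label{main2}
Let $E\neq\varnothing$ be compact and $\Lambda>\gamma_+(E)$. Then there are disks
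$B_1,\ldots,B_m$ and compact sets $K_0,\ldots,K_m$ such that
\begin{itemize}
\item[(a)] $E\subset\bigcup_iB_i$ and $\bigcup_i2B_i\subset\bigcup_jK_j$,
\item[(b)] $\sum_j\gamma_+(K_j)<C_1\Lambda$,
\item[(c)] $\sum_i\gamma_+(E\cap2B_i)<C_1\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma \ref{main1} with $N=3$, there is $\nu\in\DD$ with $\|\nu\|\leq48\Lambda$
such that the function $g=\re\CC\nu$ is larger than $3$ on $E$.

\medskip
\noindent{\bf Claim.} {\em Each $x\in E$ is the center of a disk $D$ such that
\begin{equation}\label{claim}
\gamma_+(6D\cap E)\leq312\,|\nu|(D)\quad\text{and}\quad
\gamma_+(6D\cap\{g\leq1\})\leq312\,|\nu|(D).
\end{equation}}

\begin{proof}[Proof of the claim]
Write $M(s)=|\nu|(B(x,s))$. If $M(r)\geq r/52$ for some $r>0$, then $D=B(x,r)$
works, because $\gamma_+(6D)\leq6r\leq312M(r)$. So we assume that
\begin{equation}\label{growth}
M(s)\leq s/52\qquad\text{for all $s>0$.}
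\end{equation}
We will find a scale at which the part of $\nu$ far from $x$ contributes about
$2$ to $g$. The function
$$a(s)=\re\int_{|\xi-x|>s}\frac{d\nu(\xi)}{\xi-x}$$
is continuous on $[0,\infty)$, vanishes for large $s$, and $a(0)=g(x)>3$. Take
$s_0>0$ with $a(s_0)=2$. The continuous function $M(s)/s^2$ tends to $0$ at
infinity, and so it attains its maximum over $[s_0,\infty)$ at some point $r$.
Set $D=B(x,r)$. By the choice of $r$ and \eqref{growth},
\begin{equation}\label{doub}
M(s)\leq\frac{s^2}{r^2}\,M(r)\leq\frac{s^2}{52\,r}\qquad\text{for all $s\geq s_0$.}
\end{equation}
Let $\nu_1$ be the restriction of $\nu$ to $12D$, and $\nu_2=\nu-\nu_1$. By
\eqref{doub}, $\|\nu_1\|\leq144\,|\nu|(D)$.

Notice that $\re\CC\nu_2(x)=a(12r)$. Integrating by parts and using \eqref{doub},
$$|\re\CC\nu_2(x)-2|\leq\int_{s_0}^{12r}\frac{dM(s)}s
\leq\frac{M(12r)}{12r}+\int_{s_0}^{12r}\frac{M(s)}{s^2}\,ds\leq\frac{24}{52}.$$
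If $z\in6D$ and $\xi\notin12D$, then
$|(\xi-z)^{-1}-(\xi-x)^{-1}|\leq12r\,|\xi-x|^{-2}$. So, by \eqref{growth},
$$|\CC\nu_2(z)-\CC\nu_2(x)|\leq12r\int_{12r}^\infty\frac{dM(s)}{s^2}
\leq24r\int_{12r}^\infty\frac{M(s)}{s^3}\,ds\leq\frac2{52}.$$
Therefore $|\re\CC\nu_2-2|\leq1/2$ on $6D$. As $\re\CC\nu_1=g-\re\CC\nu_2$, we
deduce that
$$\re\CC\nu_1\geq\tfrac12\ \text{ on }6D\cap E,\qquad
\re\CC\nu_1\leq-\tfrac12\ \text{ on }6D\cap\{g\leq1\}.$$
By \eqref{weak}, applied to $\nu_1$ and to $-\nu_1$, both capacities in
\eqref{claim} are at most $2\|\nu_1\|\leq288\,|\nu|(D)$.
\end{proof}

Finitely many of the disks given by the claim cover $E$. By Vitali's lemma, we
can select pairwise disjoint ones $D_1,\ldots,D_m$ so that the disks $B_i=3D_i$
still cover $E$. We define the compact sets
$$K_0=\{g\geq1\},\qquad K_i=2B_i\cap\{g\leq1\}\quad(1\leq i\leq m).$$
Then (a) holds. We have $\gamma_+(K_0)\leq\|\nu\|$ by \eqref{weak}, and
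$\sum_i|\nu|(D_i)\leq\|\nu\|$. Hence, by \eqref{claim}, each of the sums in (b)
and (c) is at most $313\,\|\nu\|\leq15024\,\Lambda<C_1\Lambda$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{secfin}

The two Main Lemmas give the test functions announced in Section \ref{secout}.
Recall that $A=10^8$.

\begin{lemma}\label{induc}
Let $n\geq0$ be an integer. For every compact set $E$ and every
$\Lambda>\gamma_+(E)$, there is $v\in\A$ such that
$$v(\infty)=1,\qquad|v|\leq3\ \text{ on }\C,\qquad|v|\leq2^{-n}\ \text{ on }E,
\qquad[v]\leq A\Lambda.$$
\end{lemma}

\begin{proof}
We argue by induction on $n$. If $n=0$ or $E=\varnothing$, we take $v\equiv1$.
Assume that the lemma holds for $n$ and all compact sets. Given
$E\neq\varnothing$ and $\Lambda>\gamma_+(E)$, let $B_i=B(x_i,r_i)$ and $K_j$ be
as in Lemma \ref{main2}, with the disks ordered so that
$r_1\geq\cdots\geq r_m$. Put $F=\bigcup_i2B_i$.

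By the induction hypothesis and (c) of Lemma \ref{main2}, there are functions
$v_i\in\A$ with $v_i(\infty)=1$, $|v_i|\leq3$ on $\C$, $|v_i|\leq2^{-n}$ on
$E\cap2B_i$, and
\begin{equation}\label{sumv}
\sum_i[v_i]\leq A\,C_1\Lambda.
\end{equation}

First we glue these functions, using a Lipschitz version of the partition of
unity of Harvey and Polking \cite{HP}. Set
$$\Theta_0=0,\qquad\Theta_i(z)=\max_{k\leq i}\,\theta\bigl(|z-x_k|/r_k\bigr),
\qquad\vphi_i=\Theta_i-\Theta_{i-1}.$$
Then $\vphi_i\geq0$, and $\vphi_i$ vanishes outside $2B_i$. The sum
$\sum_i\vphi_i=\Theta_m$ is at most $1$ everywhere and equals $1$ on $E$. Since
the radii decrease, $\Theta_i$ and $\Theta_{i-1}$ are $r_i^{-1}$-Lipschitz, and
thus $|\dbar\vphi_i|=\frac12|\nabla\vphi_i|\leq r_i^{-1}$ a.e. Define $u\in\A$ by
$$u=1-\sum_i\vphi_i\,(1-v_i)=(1-\Theta_m)+\sum_i\vphi_i\,v_i.$$
The last expression is a convex combination, and so
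\begin{equation}\label{propu}
|u|\leq3\ \text{ on }\C,\qquad|u|\leq2^{-n}\ \text{ on }E,\qquad
u=1\ \text{ on }\C\setminus F.
\end{equation}
By \eqref{rep} and \eqref{loc},
$$[\vphi_i\,(1-v_i)]\leq[v_i]+\frac1{\pi r_i}\int_{2B_i}|1-v_i|\,d\LL^2\leq5\,[v_i].$$
Together with \eqref{sumv}, this gives
\begin{equation}\label{costu}
[u]\leq5A\,C_1\Lambda.
\end{equation}

Next we apply Lemma \ref{main1} to the sets $K_j$, with $N=12$ and with
$C_1\Lambda$ in place of $\Lambda$. This is allowed by (b) of Lemma \ref{main2}.
Let $\nu$ be the resulting measure, and $w=e^{-\CC\nu}\in\A$. Since
$F\subset\bigcup_jK_j$ and $\dbar w=-w\,\dbar\,\CC\nu$, we have
\begin{equation}\label{propw}
|w|\leq3\ \text{ on }\C,\qquad|w|\leq e^{-12}\ \text{ on }F,\qquad
[w]\leq3\|\nu\|\leq850\,C_1\Lambda.
\end{equation}

We take $v=uw$. Then $v(\infty)=1$. By \eqref{propu} and \eqref{propw},
$|v|\leq3$ both on $F$ and outside $F$, and
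$|v|\leq e^{-12}2^{-n}\leq2^{-n-1}$ on $E$. Finally, $\dbar u$ vanishes outside
$F$, and so
$$[v]\leq3\,[w]+e^{-12}\,[u]\leq2550\,C_1\Lambda+5e^{-12}C_1\,A\Lambda,$$
by \eqref{costu} and \eqref{propw}. Since $2550\,C_1<A/2$ and
$10\,C_1=160000<e^{12}$, we obtain $[v]\leq A\Lambda$. Thus the lemma holds for
$n+1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Let $f$ be analytic on $\C\setminus E$, with $|f|\leq1$ and $f(\infty)=0$. Extend
it by $0$ on $E$, and fix $\Lambda>\gamma_+(E)$. By \eqref{outer}, there is
$\rho>0$ such that $\gamma_+(U_\rho(E))<\Lambda$.

The function $f_\rho=\psi_\rho*f$ is Lipschitz, is bounded by $1$, and coincides
with $f$ outside $U_\rho(E)$, by the mean value property. So \eqref{rep} shows
that $f_\rho=\CC\beta$ for some $\beta\in\MM$ supported on $U_\rho(E)$, and then
$f'(\infty)=-\beta(\C)$. Applying \eqref{pair} to the function given by Lemma
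\ref{induc} for the set $U_\rho(E)$, we get
$$|f'(\infty)|\leq2^{-n}\|\beta\|+A\Lambda\qquad\text{for all $n\geq0$.}$$
The measure $\beta$ does not depend on $n$. Letting $n\to\infty$ and then
$\Lambda\to\gamma_+(E)$, we conclude that $|f'(\infty)|\leq A\gamma_+(E)$.
\end{proof}

\end{document}
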